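# Filtered deformations in positive characteristic satisfy a polynomial identity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a filtered algebra over a field of characteristic $p>0$. We prove that if $\operatorname{gr}A$ is a finite module over a finitely generated central subalgebra, then $A$ satisfies a polynomial identity. This answers a question of Etingof in all dimensions. In characteristic zero, it follows that every semisimple Hopf action on a filtered quantization of an affine commutative domain factors through a group action.

## 1. Introduction

A *filtered deformation*, or *PBW deformation*, of a graded algebra $R$ is an algebra $A$ with an exhaustive $\mathbb N$-filtration such that $\operatorname{gr}A\cong R$. Poincaré–Birkhoff–Witt theorems, such as those of [BG, ASS], decide when a presentation defines such a deformation. We study the structure of the resulting algebras.

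In characteristic $p$, enveloping algebras of finite-dimensional Lie algebras are finite over their centres [J], so they satisfy a polynomial identity (they are *PI*). Following a question of Cuadra, Etingof and Walton [CEW], Etingof asked whether every filtered deformation of a finitely generated commutative domain in characteristic $p$ is PI [E, Question 1.1]. He noted that this was unknown even for polynomial rings.

A positive answer was known in the following cases:

- algebras generated in filtration degree one, and several families from representation theory (see [EW, §2]);
- iterated Hopf Ore extensions (Brown and Zhang [BZ]);
- Krull dimension at most two (Bell [B]);
- polynomial rings in three variables (Bell and Li [BL]).

We answer the question in full. The graded algebra need not be a domain, or even commutative.

**Main Theorem.** *Let $k$ be a field of characteristic $p>0$, and let $A$ be a $k$-algebra with an exhaustive $\mathbb N$-filtration. If $\operatorname{gr}A$ is a finite module over a finitely generated central subalgebra, then $A$ is PI.*

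The theorem covers all PBW deformations of skew group algebras $S(V)\rtimes G$ of finite groups, including the modular case, and of quantum affine spaces at roots of unity. When $k$ is algebraically closed, standard PI theory shows that the simple $A$-modules have bounded finite dimension. If moreover $\operatorname{gr}A$ is a commutative domain, the PI degree is a power of $p$ by [E, Corollary 3.2].

**Corollary.** *Let $B$ be a filtered deformation of a finitely generated commutative domain over an algebraically closed field of characteristic zero. Every action of a semisimple Hopf algebra on $B$, whether or not it preserves the filtration, factors through a group action.*

Indeed, [EW, Theorem 1.2] proves this provided the reductions of $B$ modulo large primes are PI. The Main Theorem shows that they always are.

**Outline.** One reduces to showing that a prime algebra $A$ of this kind, whose quotient ring has centre $k$, is finite-dimensional. To a critical module we attach its dimension $\omega$ and its dimension $c$ over its endomorphism ring. If $A$ were infinite-dimensional, a Frobenius argument (§3) would produce an $A$-bimodule with $c+\omega<2\operatorname{GK}A$. We then prove the opposite inequality, an analogue of Bernstein's. It is proved first over $A[y_1,\dots,y_r]$ (§4), and then over $A\otimes\Lambda$ by degenerating $\Lambda$ (§§5–6).

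## 2. Preliminaries

Throughout, $\operatorname{char}k=p>0$, modules are left modules, and $f\ll g$ means $f=O(g)$. The *symbol* of an element of a filtered space is its leading term in the associated graded space. For standard ring theory see [MR].

### 2.1. Admissible algebras

Call a filtered algebra $\Gamma=\bigcup_{j\ge0}\Gamma_j$ *admissible* if:

- each $\Gamma_j$ is finite-dimensional;
- there are $x_i\in\Gamma_{d_i}$ ($1\le i\le l$, $d_i\ge1$) whose images in $\operatorname{gr}_{d_i}\Gamma$ are central and generate a subalgebra over which $\operatorname{gr}\Gamma$ is finite.

Then $[x_i,\Gamma_j]\subseteq\Gamma_{j+d_i-1}$. Put $|\beta|=\sum\beta_i$ and $\|\beta\|=\sum d_i\beta_i$. There are finitely many $u_s\in\Gamma_{h_s}$ such that $\Gamma_j$ is spanned by the elements
$$x^\beta u_s=x_1^{\beta_1}\cdots x_l^{\beta_l}u_s,\qquad \|\beta\|+h_s\le j.$$
Admissible algebras are noetherian. They are closed under quotients, opposites, tensor products and extension of scalars.

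**Lemma 1.** *An algebra as in the Main Theorem has an admissible filtration.*

*Proof.* We refilter as in [MS]. Lift homogeneous central generators to elements $x_i$ of degree $m_i$, and homogeneous module generators to elements $u_s$ of degree $n_s$. Express $[x_i,x_j]$, $[x_i,u_s]$ and $u_su_t$ through monomials $x^\beta u_r$ of degree at most $m_i+m_j-1$, $m_i+n_s-1$ and $n_s+n_t$ respectively. Let $b\ge1$ bound every $|\beta|$ that occurs.

Give $x_i$ weight $2bm_i+1$ and $u_s$ weight $2bn_s+b$, and filter by the weight of words. An occurring monomial of old degree $m$ has weight at most $2bm+2b$. So in the new graded algebra the $x_i$ are central, and $1$ and the $u_s$ generate it as a module over the $x_i$. ∎

### 2.2. Growth

Let $D$ be a division algebra over $k$, and let $\Gamma$ be admissible. Filter $P=D\otimes\Gamma$ by $P_j=D\otimes\Gamma_j$. For a nonzero $P$-module $W$ with finite generating set $\Xi$, put $W_j=P_j\Xi$. Hilbert–Serre theory gives
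$$\dim_DW_j=\mu j^\omega+O(j^{\omega-1}).$$
The integer $\omega=\omega(W)$ is the *dimension* of $W$. The *multiplicity* $\mu$ is a positive rational number of bounded denominator, additive in the usual way. We write $\operatorname{GK}\Gamma=\omega(\Gamma)$.

**Lemma 2.** *Let $P\xi$ have dimension $\omega$ and multiplicity $\mu$.*

(a) *$\dim_DP_j\xi\ge\kappa j^\omega$ for $j\ge j_0$, where $\kappa>0$ and $j_0$ depend only on $P$.*

(b) *$\dim_DP_j\xi\ge\mu j^\omega-Cj^{\omega-1}$ for all sufficiently large $j$, where $C$ depends only on $P$ and $\mu$.*

*Proof.* The associated graded module is a quotient of $\bigoplus_sD[X_1,\dots,X_l](-h_s)$. Its standard monomials form a fixed number of downward closed subsets of $\mathbb N^l$. The multiplicity is a weighted count of the cones $\alpha+\mathbb N^\sigma$ in these subsets, where $|\sigma|=\omega$ and $\alpha$ is supported outside $\sigma$.

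By downward closure, one of these cones has $\alpha=0$. This gives (a). The number of cones is $O(\mu)$, so downward closure also gives $|\alpha|=O(\mu)$. Two distinct cones share $O(j^{\omega-1})$ points of weight at most $j$. This gives (b). ∎

### 2.3. Critical modules

A nonzero finitely generated module is *critical* if its proper quotients have smaller dimension. Its nonzero submodules are then critical, with the same dimension and multiplicity. Every nonzero module contains a cyclic critical submodule: minimize the dimension, and then the multiplicity.

Call vectors $\xi_1,\dots,\xi_s$ of a $\Gamma$-module *independent* if, for each $i$, some element of $\Gamma$ kills all the others but not $\xi_i$. Let $s_W(j)$ be the largest size of an independent subset of $W_j$.

**Lemma 3.** *If $W$ is critical, there is an integer $c=c(W)\ge0$ with $s_W(j)\asymp j^c$. The module $\Gamma/\operatorname{Ann}W_j$ embeds in $W^{s_W(j)}$. It has a filtration with $s_W(j)$ factors, each a nonzero submodule of $W$.*

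*Proof.* Pass to the quotient category by the modules of dimension less than $\omega(W)$. There $W$ is simple. So its Gabriel localization $\widehat W\supseteq W$ has a division ring $\Delta$ of endomorphisms.

Consider $\Gamma(\xi_1,\dots,\xi_s)\subseteq W^s$. It equals $W^s$ in the quotient category exactly when it meets every summand nontrivially, that is, when the $\xi_i$ are independent. By semisimplicity, this also happens exactly when the $\xi_i$ are linearly independent over $\Delta$.

Thus $s_W(j)=\dim_\Delta\Delta W_j$, the Hilbert function of a finitely generated $\Delta\otimes\Gamma$-module. A $\Delta$-basis of $\Delta W_j$ chosen in $W_j$ has the same annihilator as $W_j$. This gives the embedding, and intersecting with the submodules $W^i$ gives the filtration. ∎

We record two consequences.

- The number $c$ does not increase on passing to a critical submodule, even over a subalgebra.
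- If $c=0$, the ideals $\operatorname{Ann}W_j$ stabilize at $\operatorname{Ann}W$. Hence a faithful critical module with $\omega<\operatorname{GK}\Gamma$ has $c\ge1$.

### 2.4. Central prime algebras

A finitely generated module over a prime admissible algebra $\Gamma$ is torsion if and only if its dimension is less than $\operatorname{GK}\Gamma$. If $W\neq0$ is torsion-free, then $\Gamma$ embeds in a finite power of $W$.

Call an admissible algebra $A$ *central prime* if it is prime and its Goldie quotient ring $Q$ has centre $k$. Let $\Lambda$ be prime and admissible. Call an $A\otimes\Lambda$-module *clean* if it is torsion-free over $A$ and over $\Lambda$.

Ideals of $A\otimes\Lambda$ localize to ideals of $Q\otimes\Lambda$, and these have the form $Q\otimes I$. So every nonzero ideal of $A\otimes\Lambda$ contains some $s\otimes t$ with $s$ and $t$ regular. Hence $A\otimes\Lambda$ is prime, and nonzero clean modules are faithful. Also $A\otimes A$ is central prime, because $Q\otimes Q$ is simple with centre $k$.

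## 3. Operators of negative degree

Let $\Gamma$ be admissible, with $g=\operatorname{GK}\Gamma$. Let $W=\Gamma w\ne0$ and $W_j=\Gamma_jw$. For $F\in\Gamma$ define
$$\deg F=\inf\{e\in\mathbb Z: FW_j\subseteq W_{j+e}\text{ for all }j\}.$$
Elements of $\Gamma_N$ have degree at most $N$. For a subspace $V\subseteq\Gamma$, write $V^m$ for the span of the $m$-fold products.

**Lemma 4.** *There is $\eta>0$ with the following property. If $V\subseteq\Gamma$ is finite-dimensional and its elements have degree at most $b$, then there is a constant $C$ such that, for all $m\ge1$ and $t\ge0$,*
$$F\in V^m,\quad FW_t=0\quad\Longrightarrow\quad\deg F\le mb-\eta t+C.$$

*Proof.* Choose $N$ with $V\subseteq\Gamma_N$, and put $\partial^\alpha=(\operatorname{ad}x_l)^{\alpha_l}\cdots(\operatorname{ad}x_1)^{\alpha_1}$. In characteristic $p$, each $(\operatorname{ad}x_i)^{p^a}$ is a derivation. Expanding the $\alpha_i$ in base $p$ writes $\partial^\alpha$ as a product of only $\sigma(\alpha)=O(\log(2+|\alpha|))$ derivations.

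Apply these to a product of $m$ elements of $V$. In each term of the Leibniz expansion, at most $\sigma(\alpha)$ factors are differentiated. A factor receiving total multi-order $\alpha'$ lands in $\Gamma_{N+\|\alpha'\|-|\alpha'|}$. Therefore
$$\deg\partial^\alpha F\le mb+(N+|b|)\sigma(\alpha)+\|\alpha\|-|\alpha|\le mb+\|\alpha\|-\tfrac12|\alpha|+C',$$
with $C'$ independent of $m$ and $\alpha$. Now
$$Fx^\beta u_sw=\sum_{\alpha\le\beta}(-1)^{|\alpha|}\binom\beta\alpha x^{\beta-\alpha}(\partial^\alpha F)u_sw.$$
The terms with $\|\alpha\|+h_s\le t$ lie in $\Gamma FW_t=0$. All other terms have $|\alpha|>(t-h_s)/\max d_i$. So $\eta=1/(2\max d_i)$ works. ∎

**Lemma 5.** *Let $V$ be finite-dimensional, with all elements of negative degree. Put $e_m=-\max_{F\in V^m}\deg F$. Then $e_m/m\to\infty$.*

*Proof.* The sequence is superadditive, so $e_m/m$ tends to some $\theta\in[1,\infty]$. Suppose $\theta<\infty$, and choose $a$ with $(1+\eta)e_a>\theta a$. The space $(V^a)^m$ kills $W_{me_a-1}$. Lemma 4 gives $e_{am}\ge(1+\eta)me_a-O(1)$, which contradicts the definition of $\theta$. ∎

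The next result constructs such operators. We use Khovanskii's theorem [Kh]: if $\Sigma\subset\mathbb Z^g$ is finite and its differences generate $\mathbb Z^g$, then its $m$-fold sumset satisfies $|m\Sigma|/m^g\to\operatorname{vol}(\operatorname{conv}\Sigma)$.

**Proposition 6.** *Suppose that, for some $c$ with $2\le c\le g$,*
$$\dim_k\Gamma_N/(\Gamma_N\cap\operatorname{Ann}W_t)\le C_0\,t^cN^{g-c}\qquad(1\le t\le N).\tag{$*$}$$
*Then some non-nilpotent $F\in\Gamma$ has negative degree.*

*Proof.* Choose algebraically independent central elements $y_1,\dots,y_g\in\operatorname{gr}\Gamma$, homogeneous of the same degree $\delta>0$. Fix a monomial order. For a finite-dimensional $V\subseteq\Gamma$, let $\Sigma(V)\subset\mathbb N^g$ be the set of leading exponents of $\operatorname{gr}V\cap k[y]$. Then $m\Sigma(V)\subseteq\Sigma(V^m)$. Passing to a subspace of codimension $r$ removes at most $r$ exponents.

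Put
$$V_{N,\lambda}=\{F\in\Gamma_N:\deg F\le\lambda N\},\qquad v(\lambda)=\limsup_N|\Sigma(V_{N,\lambda})|/N^g.$$
The set $\Sigma(\Gamma_N)$ consists of the lattice points of a simplex, and $v(1)=v_0:=1/(g!\,\delta^g)$. We claim that
$$v(\lambda)>v_0/2,\quad 0<\epsilon\le1\quad\Longrightarrow\quad v(\lambda-\eta\epsilon/2)\ge v(\lambda)-C_0\epsilon^c.\tag{1}$$

Take $N$ large in a sequence realizing the limsup. Put $V=V_{N,\lambda}$ and $\Sigma=\Sigma(V)$. The density of $\Sigma$ in the simplex exceeds $1/2$ by a fixed amount, so $\Sigma$ meets its translate by each coordinate vector. Hence its differences generate $\mathbb Z^g$. Also $\operatorname{vol}(\operatorname{conv}\Sigma)\ge|\Sigma|-O(N^{g-1})$. Khovanskii's theorem gives
$$\liminf_m|\Sigma(V^m)|/(mN)^g\ge|\Sigma|/N^g-O(1/N).$$

Let $t=\lfloor\epsilon mN\rfloor$. By $(*)$, the elements of $V^m$ killing $W_t$ form a subspace of codimension at most $C_0\epsilon^c(mN)^g$. By Lemma 4, this subspace lies in $V_{mN,\lambda-\eta\epsilon/2}$ for large $m$. Letting $m\to\infty$ and then $N\to\infty$ proves (1).

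Since $c\ge2$, we can choose $\epsilon$ with $\lceil4/(\eta\epsilon)\rceil C_0\epsilon^c<v_0/2$. Applying (1) $\lceil4/(\eta\epsilon)\rceil$ times, starting at $\lambda=1$, gives $v(-1)>0$. So some element of negative degree has a nonzero symbol in $k[y]$. It is not nilpotent. ∎

The following argument is modelled on the zero estimates of transcendence theory [P].

**Proposition 7.** *Let $\Gamma=A\otimes\Lambda$, with $A$ central prime and $\Lambda$ prime admissible. Let $W\neq0$ be a clean cyclic module satisfying $(*)$ for some $2\le c\le g$. Suppose its nonzero submodules have dimension at least $\omega_0$.*

(a) *There is a clean critical module $W'$ whose invariants satisfy $\omega'\ge\omega_0$, $c'\ge1$ and $c'+\omega'<g$.*

(b) *Suppose the module constructed in* (a) *has $\omega'=\omega_0$. If a quotient of $\Gamma/\operatorname{Ann}W_j$ has a filtration with $r_j$ factors, each a nonzero submodule of $W$, then $r_j=o(j^{g-\omega_0})$.*

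*Proof.* Let $J$ be the left ideal generated by all elements of negative degree. Write $J=\Gamma V$, where $V\subseteq\Gamma_b$ is a subspace of such elements containing the non-nilpotent $F$ of Proposition 6. Put $Y=\Gamma/J$. Since $Jw=0$, the module $W$ is a quotient of $Y$.

Choose a finite filtration of $Y$ whose factors are $A$-torsion, $\Lambda$-torsion, or cyclic, clean and critical. The hypothesis on $W$ forces some clean factor to have dimension at least $\omega_0$. Let $W'$ be a clean factor of largest dimension $\omega'$.

Consider the Serre subcategory generated by the $A$-torsion modules, the $\Lambda$-torsion modules, and the modules of dimension less than $\omega'$. Write $\operatorname{len}$ for length in the quotient category. Then $\operatorname{len}Y<\infty$, and each nonzero submodule of $W'$ has length one. We claim that
$$\operatorname{len}(\Gamma/\Gamma V^m)\ll m^{g-\omega'}.\tag{2}$$

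The module $\Gamma V^i/\Gamma V^{i+1}$ is generated by elements of $V^i$, whose images are killed by $V$. So $\Gamma/\Gamma V^m$ has a filtration whose factors are quotients of $Y$, with generators in $\Gamma_{bm}$. By Lemma 2(a), each factor of dimension at least $\omega'$ contributes at least $\kappa m^{\omega'}$ to $\dim_k\Gamma_{(b+1)m}$. Hence there are $O(m^{g-\omega'})$ such factors. Each has length at most $\operatorname{len}Y$, and the others have length zero. This proves (2).

Let $W'$ be generated by the image of an element of $\Gamma_a$. By Lemma 5, there is $m=m(j)=o(j)$ with $V^m\Gamma_{j+a}\subseteq J$. Then $V^m$ kills both $W'_j$ and $W_j$. Lemma 3 and (2) give
$$s_{W'}(j)\ll m(j)^{g-\omega'}.$$
If $\omega'=g$, then $c'=0$. So $\operatorname{Ann}W'_j=\operatorname{Ann}W'=0$ for large $j$, although this annihilator contains $F^m\neq0$. Hence $\omega'<g$. It follows that $c'\ge1$ and $c'<g-\omega'$, proving (a).

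If $\omega'=\omega_0$, every nonzero submodule of $W$ has positive length. So (b) also follows from (2). ∎

## 4. Bernstein's inequality with central variables

In §§4–6, $A$ is central prime, $Q$ is its quotient ring, and $n=\operatorname{GK}A$.

**Proposition 8.** *Let $W$ be a clean critical module over $\Gamma=A\otimes k[y_1,\dots,y_r]$, with $\omega(W)<n+r$. Then $c(W)+\omega(W)>n+r$.*

*Proof.* We use induction on $r$. For $r=0$ there are no such modules. Let $r\ge1$ and $A'=A[y_1,\dots,y_{r-1}]$. We may assume that $W$ is cyclic. Write $c$ and $\omega$ for its invariants, so that $c\ge1$. Every critical $A'$-submodule of $W$ is clean, with invariants at most $c$ and $\omega$. We exclude three cases.

*Case 1: $c+\omega<n+r$.* Then $\omega<n+r-1$, and any critical $A'$-submodule contradicts the induction hypothesis.

*Case 2: $c+\omega=n+r$ and $c\ge2$.* The left side of $(*)$ is at most $s_W(t)\dim_kW_{2N}\ll t^cN^\omega$. Proposition 7(a) produces a module excluded by Case 1.

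*Case 3: $c=1$ and $\omega=n+r-1$.* By induction, every critical $A'$-submodule has dimension $n+r-1$. So $W$ is torsion-free over $A'$.

A torsion-free module over a prime Goldie algebra embeds in a free module over its quotient ring. Hence $W\otimes W$ is torsion-free over $A'\otimes A'$, and clean over $\Gamma\otimes\Gamma=(A\otimes A)\otimes k[y,y']$. In particular, its nonzero submodules have dimension at least $2\omega$.

Squaring the bound $s_W(t)\dim_kW_{2N}\ll tN^\omega$ shows that $W\otimes W$ satisfies $(*)$ with $c=2$ and $g=2\omega+2$. Apply Proposition 7 with $\omega_0=2\omega$. Part (a) forces $\omega'=2\omega$.

Now $(\Gamma/\operatorname{Ann}W_j)^{\otimes2}$ is a quotient of $(\Gamma\otimes\Gamma)/\operatorname{Ann}(W\otimes W)_{2j}$. By Lemma 3, it has a filtration whose factors are $s_W(j)^2\asymp j^2$ nonzero submodules of $W\otimes W$. This contradicts part (b). ∎

**Corollary 9.** *Let $C$ be an extension field of $k$. Let $U$ be a critical module over the admissible $C$-algebra $A_C=A\otimes C$, torsion-free over $A$. If $U$ has dimension $a$, then $c(U)\ge n-a$.*

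*Proof.* We may assume that $a<n$ and $U=A_Cu$. The annihilator of $u$ is defined over a finitely generated subfield $C_0$. This field is finite over a purely transcendental subfield $k(y_1,\dots,y_r)$. So $A_{C_0}u$ has dimension $a$ as an $A_{k(y)}$-module. Choose a cyclic critical $A[y]$-submodule $W$ of it. Then $W$ is clean and $c(W)\le c(U)$. By Proposition 8, it suffices to prove that $\omega(W)\le a+r$.

Filter $W$ by degree in $A$ alone. The graded module is finitely generated over a polynomial ring $k[X,y]$, so some nonzero $f\in k[y]$ kills its $k[y]$-torsion. Put $y_0=1/f$, and regard $W[1/f]$ as a cyclic $A[y_0,\dots,y_r]$-module. Its graded module is torsion-free over $k[y]$, and so has Krull dimension at most $a+r$. Passing further to the graded module for degree in $y_0,\dots,y_r$ preserves this dimension.

The relations of the resulting bigraded module are generated by the iterated leading forms of finitely many relations of $W[1/f]$. Multiply degrees in $A$ by a large integer, and give each $y_i$ degree one. These iterated leading forms then become symbols for an admissible filtration. Hence $\omega(W)\le\omega(W[1/f])\le a+r$. ∎

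## 5. Counting differential operators

Let $z=(z_1,\dots,z_d)$ be central variables of positive degree, where $d\ge0$. Let $E$ be the quotient ring of $A[z]$.

**Proposition 10.** *Let $\mathcal M$ be an $E$-module of finite length, with a commuting action of a division $k$-algebra $G$. Let $B_1\subseteq B_2\subseteq\cdots$ be $k$-subspaces which together generate $\mathcal M$ over $E$, with*
$$A[z]_NB_{N'}\subseteq B_{N+N'},\qquad\dim_kB_N\ll N^\omega,\qquad\dim_GGB_N\ll N^c.$$
*Let $\Theta_N$ be $k$-spaces of endomorphisms of $\mathcal M$ commuting with $A$ and $G$. Suppose that $\Theta_NB_{N'}\subseteq B_{N+N'}$, and that $(\operatorname{ad}z_i)^{bN}\Theta_N=0$ for a fixed integer $b$ and all $i$. Then*
$$\dim_k\Theta_N\ll N^{c+\omega-n}.$$

*Proof.* Choose a composition series $(\mathcal M_i)$ of $\mathcal M$ over $E\otimes G$, and fix a factor $X=\mathcal M_i/\mathcal M_{i-1}$. Let $\Theta'_N$ be the space of maps $\mathcal M\to X$ induced by those elements of $\Theta_N$ whose image lies in $\mathcal M_i$. It suffices to bound $\dim_k\Theta'_N$. Let $B'_N$ be the image of $B_N\cap\mathcal M_i$ in $X$.

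Let $C$ be the centre of $G$, and put $\rho=\dim_CC\Theta'_N$. We may assume $\rho>0$. Then also $\rho=\dim_GG\Theta'_N$. Indeed, conjugating a shortest relation $\theta_1+\sum_{i>1}\gamma_i\theta_i=0$ by elements of $G$ shows that all $\gamma_i$ lie in $C$.

Let $a$ be the least dimension of a nonzero cyclic $A_C$-submodule of $X$. Let $\lambda$ be the least dimension of a nonzero cyclic $A_C[z]$-submodule of $X$. Both are measured over $C$.

**Step 1: generators.** Call a vector *small* if it generates an $A_C$-module of dimension at most $a$ and an $A_C[z]$-module of dimension at most $\lambda$. Each of these two conditions defines a nonzero $A[z]\otimes G$-submodule of $X$, which spans $X$ over $E$. So $X$ modulo its small vectors is torsion over $A[z]$. By the dimension criterion of §2.4, it is also torsion over $A[z^q]=A[z_1^q,\dots,z_d^q]$ for every $q$.

Each $\theta\in\Theta'_N$ commutes with the $z_i^q$ for a large power $q$ of $p$. The set $\bigcap_\alpha\ker(\theta z^\alpha)$ is an $A_C[z]$-submodule whose quotient is torsion-free over $A[z]$. So it is an $E$-submodule. Let $\mathcal K$ be the intersection of these submodules over all $N$ and $\theta$. By finite length, finitely many suffice. Thus $\mathcal M/\mathcal K$ embeds $A_C[z^q]$-linearly in a finite power of $X$, for some $q$.

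After clearing denominators, we obtain a finite set $\Xi\subseteq B_{N_0}$ which spans $\mathcal M$ over $E$ and whose image $\overline\Xi$ in $\mathcal M/\mathcal K$ consists of small vectors. This set does not depend on $N$.

**Step 2: test vectors.** Suppose that $\theta\in G\Theta'_N$ kills all $z^\alpha\overline\Xi$ with every $\alpha_i<bN$. The commutator hypothesis shows that $\theta$ kills $A[z]\overline\Xi$. Hence $\theta=0$.

List these vectors in some order. Keep a vector if, modulo the $A_C$-submodule generated by its predecessors, it generates an $A_C$-module of dimension at least $a$. By the minimality of $a$, a map $\theta$ vanishing on the retained vectors vanishes on all of them.

By Lemma 2(a), each retained vector contributes $\gg N^a$ to the $C$-dimension of $A_C[z]_{O(N)}\overline\Xi$, which is $O(N^\lambda)$. So the number $K$ of retained vectors satisfies
$$K\ll N^{\lambda-a}.\tag{3}$$
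Evaluation identifies $G\Theta'_N$ with a $G$-subspace $H\subseteq(GB'_{O(N)})^K$ of dimension $\rho$.

**Step 3: a bound for $\rho$.** The space $H$ is killed by $I=\operatorname{Ann}_{A_C}\overline\Xi$, so $H\subseteq\operatorname{Hom}_{A_C}(A_C/I,X^K)$. The module $A_C/I$ has dimension at most $a$. Fix a filtration of it with cyclic critical factors.

Filter $H$ by vanishing on the terms of that filtration. For some factor $U=A_Cu$, we obtain a $G$-subspace $H'\subseteq\operatorname{Hom}_{A_C}(U,X^K)$ with
$$\dim_GH'\gg\rho,\qquad H'(u)\subseteq(GB'_{O(N)})^K.$$
By the minimality of $a$, the module $U$ has dimension $a$, and every nonzero element of $H'$ is injective. In particular, $U$ is torsion-free over $A$.

Corollary 9 gives $s\gg N^{n-a}$ independent vectors $u_1,\dots,u_s\in U_N$. The $G$-linear map
$$(H')^s\to(GB'_{O(N)})^K,\qquad(h_i)\mapsto\sum_ih_i(u_i)$$
is injective. To see this, apply to a vanishing sum an element of $A_C$ that kills all but one of the $u_i$, and use the injectivity of nonzero elements of $H'$. Therefore $\rho N^{n-a}\ll KN^c$. With (3), this gives
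$$\rho\ll N^{\lambda+c-n}.\tag{4}$$

**Step 4: from $C$ to $k$.** Put $\tau=\dim_k\Theta'_N/\rho$. Choose a minimal nonzero $k$-subspace $V\subseteq\Theta'_N$ with $\dim_kV\ge\tau\dim_CCV$. For any $C$-linear map $\phi$ defined on $CV$, minimality applied to $V\cap\ker\phi$ gives
$$\dim_k\phi(V)\ge\tau\dim_CC\phi(V).$$
The same inequality holds for a finite sum of such images in a common $C$-space. Indeed, we can add them one at a time, working modulo the $C$-span of the earlier ones.

Choose a test vector $\xi$ with $V(\xi)\ne0$. The space $A[z]_NV(\xi)\subseteq B'_{O(N)}$ is such a sum. By Lemma 2(a), its $C$-span has dimension $\gg N^\lambda$. Hence $\tau\ll N^{\omega-\lambda}$. Multiplying by (4) finishes the proof. ∎

## 6. Bernstein's inequality for bimodules

**Theorem 11.** *Let $\Lambda$ be prime admissible, and let $W$ be a clean critical module over $\Gamma=A\otimes\Lambda$. Then*
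$$c(W)+\omega(W)\ge n+\operatorname{GK}\Lambda.$$

*Proof.* We construct data as in Proposition 10 with $\dim_k\Theta_N=\dim_k\Lambda_N$.

Write $Q=\operatorname{Mat}_m(D)$, with $D$ a division algebra. Filter $P=Q\otimes\Lambda=D\otimes\operatorname{Mat}_m(\Lambda)$ by $P_j=Q\otimes\Lambda_j$. After replacing $W$ by a cyclic submodule $\Gamma w$, we may assume that $T=Q\otimes_AW=Pw$ is a critical $P$-module. Let $d$ be its dimension, measured over $D$. Write $c=c(W)$ and $\omega=\omega(W)$.

If $d=0$, then $T$ is simple. Take $\mathcal M=T$, $G=\operatorname{End}_PT$, $B_N=W_N$ and $\Theta_N=\Lambda_N$. Jacobson density gives $\dim_GGW_N\le s_W(N)$, so Proposition 10 applies. From now on assume $d\ge1$.

**Step 1: microlocalization.** By prime avoidance, choose central elements $z_1,\dots,z_d\in\operatorname{gr}\Lambda$, homogeneous of one degree $\delta>0$, such that $\operatorname{gr}T$ is finite over $D[z]$. Since $T$ has dimension $d$, the $z_i$ are algebraically independent, and $\operatorname{gr}T$ is not torsion over $D[z]$. Choose lifts $\zeta_i\in\Lambda_\delta$.

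Let $S$ be the set of nonzero homogeneous elements of $D[z]$. It is an Ore set in $\operatorname{gr}P$, because $\operatorname{gr}P$ is spanned over $D[z]$ by elements commuting with $D[z]$. Put $\mathbb F=S^{-1}D[z]$. This is a graded division ring, equal to $\mathbb F_0[z_1^{\pm1}]$.

We use the following standard facts about algebraic microlocalization [AVV; LV, Chapters II and IV]. Since $\operatorname{gr}P$ is noetherian, there is a complete $\mathbb Z$-filtered ring $\widehat P$, with a flat filtered map $P\to\widehat P$, such that
$$\operatorname{gr}\widehat P=S^{-1}\operatorname{gr}P,\qquad\operatorname{gr}(\widehat P\otimes_PT')=S^{-1}\operatorname{gr}T'$$
for every module $T'$ with a good filtration. Good filtrations on $\widehat P$-modules are separated and complete, and induce good filtrations on submodules.

The module $\widehat T=\widehat P\otimes_PT$ is nonzero. It has finite length, because its graded module is finite-dimensional over $\mathbb F$. Let $M$ be a simple quotient, and put $\Delta=\operatorname{End}_{\widehat P}M$. Proper quotients of $T$ have dimension less than $d$, so they microlocalize to zero. Hence $T\to M$ is injective.

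By Lemma 3 and flatness, $\widehat P/\widehat P\operatorname{Ann}_\Gamma W_N$ embeds in $\widehat T^{s_W(N)}$. By Jacobson density, it maps onto $M^{\dim_\Delta\Delta W_N}$. Thus
$$\dim_\Delta\Delta W_N\ll N^c.\tag{5}$$

**Step 2: a filtration compatible with $\Delta$.** This step adapts the extremal norms used for joint spectral radii (compare [BW]).

Let $\ell=\dim_{\mathbb F}\operatorname{gr}M$, and multiply all degrees in $\widehat P$ by $\ell$. We keep the notation $P_j$, $T_j=P_jw$ and $\Lambda_j$ for the original filtrations. Call a good $\mathbb Z$-filtration $L$ of $M$ a *lattice*, and put $L(e)_j=L_{j+e}$. Any lattice lies between two shifts of any other.

For $L\subseteq L'$, define the index $[L':L]$ by summing the lengths of $L'_j/L_j$ over $j$ modulo $\ell\delta$. Here length means the total $\mathbb F_0$-dimension of the composition factors over $\widehat P_{\le0}$. It is periodic in $j$, by multiplication by the unit $\zeta_1$. Extend the index additively to all pairs of lattices. Then $[L(1):L]=\ell$ for every $L$.

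For $\gamma\in\Delta^\times$, the number $v(\gamma)=[\gamma L:L]/\ell$ is independent of $L$. It is an integer, as we see by taking $L$ with jumps only at multiples of $\ell$. Thus $\gamma*L=(\gamma L)(-v(\gamma))$ defines an action of $\Delta^\times$ on lattices, with $[\gamma*L:L]=0$. We show that this action has a fixed point.

(i) *A directed union of lattices is a lattice, unless every lattice is contained in one of its members.*

Let $L^\infty$ be the union. The submodule $\bigcap_jL^\infty_j$ is $0$ or $M$. If it is $M$, the second alternative holds. Suppose it is $0$. The space $\operatorname{gr}L^\infty$ is a direct limit of $\ell$-dimensional $\mathbb F$-spaces. So some member $L$ satisfies $L^\infty_j=L_j+L^\infty_{j-1}$ for all $j$. Completeness of $L$ and separatedness of $L^\infty$ give $L^\infty=L$.

(ii) *If $\gamma*L\subseteq L(e)$ with $e>0$, then the endomorphism of $\operatorname{gr}L$ of degree $v(\gamma)+e$ induced by $\gamma$ is nilpotent.*

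The lattices $\gamma^{-i}*L(ei)$ increase, with unbounded index. By (i), one of them contains $L(1)$. This means $\gamma^i*L\subseteq L(ei-1)$.

(iii) *The sum $\sum_\gamma\gamma*L$ is a lattice, and hence a fixed point.*

Otherwise, (i) gives a finite set $\Sigma\subset\Delta^\times$ with $\Sigma*L\supseteq L(1)$, where $\Sigma*L$ denotes the sum of the translates. Let $e_t$ be least with $\Sigma^t*L\subseteq L(e_t)$. By subadditivity, $e_t/t$ has a limit $\theta\ge1$. This limit does not depend on $L$.

Fix $t\ge1$ and put $e=\lceil t\theta\rceil$. Then
$$L'=\sum_{i\ge0}\Sigma^{ti}*L(-ei)$$
is a lattice. If it were not, a partial sum over $i\le i_0$ would contain $L(1)$. Iterating this inclusion $h$ times would give $h\le\max_{i\le i_0h}(e_{ti}-ei)=o(h)$, which is absurd.

We have $\Sigma^t*L'\subseteq L'(e)$. By (ii), the induced endomorphisms of the $\ell$-dimensional space $\operatorname{gr}L'$ generate a semigroup of nilpotent maps. Levitzki's theorem [K] says that in a semigroup of nilpotent $\ell\times\ell$ matrices over a division ring, every product of $\ell$ elements vanishes. Therefore $\Sigma^{t\ell}*L'\subseteq L'(\ell e-1)$, and so
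$$\lceil t\theta\rceil-t\theta\ge1/\ell\qquad\text{for every }t\ge1.$$
No real number $\theta$ has this property. This proves (iii).

Filter $M$ by a fixed lattice, shifted so that $w$ has degree zero. Every $\gamma\in\Delta^\times$ now induces an automorphism of $\operatorname{gr}M$ of degree $v(\gamma)$. These automorphisms span a $\mathbb Z$-graded division ring, which is an Ore domain. Let $G$ be its division ring of fractions.

**Step 3: nonzero elements of $T_N$ have degree at least $-O(N)$ in $M$.** Suppose $0\ne\xi\in T_N$ has degree less than $-\ell\delta h$, where $h\ge1$. Then the elements of $P_{\delta j}\xi$ have degree less than $\ell\delta(j-h)$.

The vectors $\zeta^\alpha w$ with $j-h\le|\alpha|\le j$ have $D$-independent symbols, of degree at least $\ell\delta(j-h)$. So their $D$-span meets $P_{\delta j}\xi$ in zero. Both spaces lie in $T_{\delta j+N}$.

Since $T$ is critical, $P\xi$ has the same multiplicity $\mu$ as $T$. Lemma 2(b) gives, for large $j$,
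$$\mu(\delta j)^d-C_1j^{d-1}+\kappa_1hj^{d-1}\le\mu(\delta j+N)^d+C_2j^{d-1},$$
with positive constants independent of $\xi$, $h$ and $N$. Letting $j\to\infty$ gives $h\ll N$.

**Step 4: symbols.** Put $\mathcal M=\operatorname{Frac}(D[z])\otimes_{D[z]}\operatorname{gr}M$. This is an $E$-module of finite length containing $\operatorname{gr}M$. Nonzero elements of the graded division ring of Step 2 act on it injectively, hence bijectively. So $G$ acts on $\mathcal M$, commuting with $E$.

Let $B_N$ be the $k$-span of the symbols of elements of $W_N$. Then $\dim_kB_N=\dim_kW_N$ and $A[z]_NB_{N'}\subseteq B_{N+N'}$. Vectors with $G$-independent symbols are $\Delta$-independent, so (5) gives $\dim_GGB_N\ll N^c$.

The $B_N$ generate $\mathcal M$ over $E$. To see this, write a nonzero $\xi\in M$ as $\pi w$ with $\pi\in\widehat P$. Using $\operatorname{gr}\widehat P=S^{-1}\operatorname{gr}P$ repeatedly, we find $s\in P$ with symbol in $S$ such that $s\pi=\pi'+\pi''$, where $\pi'\in P$ and $\deg\pi''-\deg s$ is as small as we wish. Then $s\xi$ has the same symbol as $\pi'w\in T$. A regular element of $A$ multiplies $\pi'w$ into $W$.

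For $0\neq f\in\Lambda$, let $\nu(f)$ be its degree as an operator on the filtered space $M$. Let $\bar f\ne0$ be the induced operator of that degree on $\operatorname{gr}M$. Since $W$ is clean, some finite subset of $W$ has zero annihilator in $\Lambda$. Applying Step 3 to the images of this subset gives $\nu(f)\ge-O(N)$ for all nonzero $f\in\Lambda_N$.

The operator $(\operatorname{ad}z_i)^t\bar f$ is the map of degree $\nu(f)+\ell\delta t$ induced by
$$(\operatorname{ad}\zeta_i)^tf\in\Lambda_{N+t(\delta-1)}.$$
It vanishes once $t>N-\nu(f)/\ell$, and hence for $t=bN$ with a fixed $b$. In particular, $\bar f$ commutes with $D[z^q]$ for a large power $q$ of $p$, so it extends to $\mathcal M$. It commutes with $A$ and $G$, and it maps $B_{N'}$ into $B_{N+N'}$.

Let $\Theta_N$ be the span of the $\bar f$ with $0\ne f\in\Lambda_N$. It is the associated graded space of $\Lambda_N$ for $\nu$, so $\dim_k\Theta_N=\dim_k\Lambda_N$. Proposition 10 now gives $\operatorname{GK}\Lambda\le c+\omega-n$. ∎

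## 7. Proof of the Main Theorem

We first show that a central prime admissible algebra $A$ is finite-dimensional. Suppose $n=\operatorname{GK}A\ge1$. Replacing $A$ by $A\otimes A$, we may assume $n\ge2$.

The bimodule $W=A$ is a clean cyclic module over $\Gamma=A\otimes A^{\mathrm{op}}$, and $\operatorname{GK}\Gamma=2n$. For $1\le t\le N$,
$$\dim_k\Gamma_N/(\Gamma_N\cap\operatorname{Ann}W_t)\le\dim_kA_t\cdot\dim_kA_{2N}\ll t^nN^n.$$
So $(*)$ holds with $c=n$. Proposition 7 gives a clean critical $\Gamma$-module with $c'+\omega'<2n$. This contradicts Theorem 11.

Now let $A$ be as in the Main Theorem. By Lemma 1, it is admissible, hence noetherian. It has finitely many minimal primes, with nilpotent intersection. So it suffices to treat the case where $A$ is prime.

Let $Z$ be the centre of its quotient ring $Q$. The subalgebra $ZA\subseteq Q$ is a quotient of $Z\otimes A$, so it is admissible over $Z$. Its quotient ring is $Q$, so it is central prime over $Z$. By the first part, $ZA$ is finite-dimensional over $Z$. Hence $A$ satisfies a polynomial identity. ∎
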